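\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\Z}{\mathbb Z}\nc{\N}{\mathbb N}\nc{\CC}{\mathbb C}\nc{\RR}{\mathbb R}
\nc{\g}{\mathfrak g}\nc{\h}{\mathfrak h}\nc{\n}{\mathfrak n}
\nc{\m}{\mathfrak m}\nc{\p}{\mathfrak p}\nc{\gl}{\mathfrak{gl}}
\nc{\hg}{\widehat{\mathfrak g}}\nc{\hn}{\widehat{\mathfrak n}}
\nc{\la}{\lambda}\nc{\al}{\alpha}\nc{\ka}{\kappa}\nc{\tk}{\tilde\kappa}
\nc{\hla}{\hat\lambda}\nc{\hmu}{\hat\mu}\nc{\hnu}{\hat\nu}
\nc{\OO}{\mathcal O}\nc{\F}{\mathcal F}\nc{\LF}{L\mathcal F}
\nc{\M}{\mathcal M}\nc{\NN}{\mathcal N}\nc{\PP}{\mathcal P}\nc{\DD}{\mathcal D}
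\nc{\ff}{\mathbf f}\nc{\La}{\Lambda}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\holim}{holim}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\begin{document}

\title{A Kazhdan--Lusztig equivalence for affine Lie superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every basic Lie superalgebra $\g$ and every non-critical level, we construct a functor from the BGG category of the affine Lie superalgebra $\hg$ to modules over a quantum supergroup of $\g$. Its derived functor is fully faithful on a subcategory containing all Verma, Weyl and Wakimoto modules, and we determine the image. At roots of unity the quantum supergroup comes from an integral form lying between those of De Concini--Kac and Lusztig, which is singled out by the signs of certain conformal weights. As a consequence, all non-critical irreducible highest weight characters of $\hg$ are determined by the quantum supergroup.
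\end{abstract}

\subjclass[2020]{17B67, 17B37, 17B69}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A standard way to study modules over a Lie superalgebra is to match them with modules over a better understood algebra. Cheng, Kwon and Wang \cite{CKW} did this for a large family of Kac--Moody Lie superalgebras by means of super duality. They point out that the Lie algebra attached in this way to an affine Lie superalgebra is not a Kac--Moody algebra, so that their character formulas do not reach this case. For affine Lie algebras there is a different partner, discovered by Kazhdan and Lusztig \cite{KL}: the quantum group of the underlying finite-dimensional Lie algebra.

The purpose of this paper is to establish such a correspondence for the untwisted affine Lie superalgebra $\hg$ of any basic Lie superalgebra $\g$, the exceptional ones included. The shifted level $\ka=k+h^\vee$ is any non-zero complex number, and no integrality is imposed on weights. We define a form $U_\ka$ of the quantum supergroup of $\g$ at $q=e^{\pi\sqrt{-1}/\ka}$. We show that it acts on the coinvariants $\F(X)$ of any module $X$ in the BGG category $\OO_\ka$ with respect to a regular character of $t^{-1}\g[t^{-1}]$. Our main result (Theorem~\ref{thm:main}) is that the derived functor is an equivalence
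\[
\LF:\ \DD_\ka\ \xrightarrow{\ \sim\ }\ \DD_q .
\]
Here $\DD_\ka$ consists of the complexes built, with finite multiplicities, from Verma modules whose highest weights are bounded above as weights of $\g$. The category $\DD_q$ is the derived BGG category of $U_\ka$, cut down by a positive energy condition. In particular:
\begin{itemize}
\item[(i)] The functor $\F$ sends Wakimoto modules to coVerma modules, and it preserves all $\Hom$ and $\Ext$ groups among Verma, Weyl and Wakimoto modules.
\item[(ii)] The images of Verma modules have a characterization in terms of $U_\ka$ alone, and they determine the characters of all irreducible modules in $\OO_\ka$.
\end{itemize}

For Lie algebras, a derived equivalence between the affine BGG category and modules over a mixed quantum group was conjectured by Gaitsgory \cite{Ga1}. It was proved by Chen and Fu \cite{CF} at negative levels, away from small roots of unity; see also \cite{Li} for positive levels. For Lie superalgebras a Kazhdan--Lusztig correspondence has been expected (see \cite{CL}). To our knowledge it has been proved only for $\gl(1|1)$ \cite{CLR} and, at irrational levels, for $\mathfrak{osp}(1|2n)$ \cite{CMY}. Those two results concern modules which are locally finite over $\g$, and they include the braided tensor structure, which we do not treat. Mixed quantum supergroups also occur in the work of Travkin and Yang \cite{TY} on the Gaiotto conjecture.

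The main new feature of the super case is that positive and negative levels cannot be treated separately. At a rational level the two simple factors of the even part of $\gl(m|n)$ have levels of opposite signs. Accordingly, $U_\ka$ contains divided powers of the raising operators for one factor and of the lowering operators for the other (Example~\ref{ex:gl}). We define $U_\ka$ by a rule which is uniform in $\g$ and $\ka$ and needs no restriction on the order of $q$. The rule is close in spirit to Gaitsgory's inductive description of quantum groups by factorization algebras \cite{Ga2}.

The proof combines several known ideas. That screening operators generate a quantum group, and that its singular vectors give maps of Wakimoto modules, goes back to \cite{BMP,FF,SV}. Coinvariants with an irregular singularity and the corresponding integrals appear in \cite{FFT,FMTV,GT}, and Toledano Laredo and Xu \cite{TX} obtained formal quantum groups from such a singularity. The relation between Wakimoto modules and twisting functors is found in \cite{Ark,Ara}. Deforming a highest weight category and reducing to codimension one is the method of \cite{AJS,Fi}. To handle all levels at once, we deform the level together with the weight, and we read off the integral form from products of screening currents regarded as distributions.

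Sections~\ref{sec:affine} and~\ref{sec:quantum} introduce the two sides of the equivalence. In Section~\ref{sec:wak} we study Wakimoto modules for a sequence of Borel subalgebras, and in Section~\ref{sec:whit} we show that they are acyclic for $\F$. Their coinvariants are computed by screening integrals in Section~\ref{sec:screen}. The equivalence is proved in Section~\ref{sec:equiv} and applied to characters in Section~\ref{sec:char}.

\section{Affine Lie superalgebras}\label{sec:affine}

We write $\N=\{1,2,\dots\}$ and $\Z_+=\N\cup\{0\}$. Throughout, $\g$ is \emph{basic}: it is a simple Lie algebra, or one of $\gl(m|n)$, $\mathfrak{sl}(m|n)$ with $m\ne n$, $\mathfrak{osp}(m|2n)$, $D(2|1,\al)$, $G(3)$, $F(3|1)$. Fix a non-degenerate even invariant form $(\ ,\ )$ and a triangular decomposition $\g=\n^-\oplus\h\oplus\n$, with positive roots $\Phi^+$, simple roots $\al_i$ $(i\in I)$ and Weyl vector $\rho$. Put $Q^+=\sum_i\Z_+\al_i$, and write $\mu\le\la$ if $\la-\mu\in Q^+$. The parity of $\beta$ in the root lattice is $|\beta|\in\{0,1\}$, and $\PP(\beta)=\dim U(\n)_\beta$.

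Fix $\ka\in\CC^\times$. Let $\hg$ be the central extension of $\g[t,t^{-1}]$ defined by the form $\ka(\ ,\ )-\frac12\mathrm{Kil}$, where $\mathrm{Kil}$ is the Killing form. The central element always acts by $1$. Left modules are graded by weights $\hla=\la-r\delta$, where $\la\in\h^*$ is the \emph{finite part} and $r\in\CC$ is the \emph{energy}. As usual we let the parity of a vector be determined by its weight.

Let $R$ be the ring of convergent power series in $(\tau,\hbar)\in\h^*\times\CC$, and put $\tk=\ka+\hbar$. For a commutative $R$-algebra $B$, a module \emph{over $B$} has level $\tk$ in place of $\ka$, and $\h$ acts on its weight space $\hla$ by $\la+\tau$. We regard $\CC$ as the residue field of $R$. The Casimir operator acts on a module of highest weight $\hla=\la-r\delta$ by
\[
C(\hla)=(\la+\tau,\la+\tau+2\rho)-2\tk r .
\]

We need a sequence of Borel subalgebras. A real linear function $x$ on the root lattice of $\g$ assigns to $\beta+n\delta$ the \emph{degree} $x(\beta)+n$. Start from a point with $0<x(\al)<1$ for all $\al\in\Phi^+$, and move along a generic line on which all $x(\al_i)$ increase. The line passes through a sequence of alcoves, indexed by $k\in\Z$ with $k=0$ at the start. The $k$th alcove gives a positive system with subalgebras $\hn_k^\pm$. In passing from $k$ to $k+1$, one real root $\gamma$ with finite part in $\Phi^+$ becomes positive, together with $2\gamma$ if $\gamma$ is odd and non-isotropic. Note that
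\begin{equation}\label{eq:far}
\text{a fixed $\beta+n\delta$ with $\beta>0$ has positive degree for $k\gg0$ and negative degree for $k\ll0$.}
\end{equation}
Let $\sigma_0=0$ and $\sigma_{k+1}=\sigma_k-\sum(-1)^{|\gamma'|}\gamma'$, summed over the roots $\gamma'$ which become positive. \emph{In the $k$th alcove we subtract $\sigma_k$ from all weights of modules.} This compensates the change of the Weyl vector, so the Casimir operator acts on the Verma module $M_k(\hla)$ by $C(\hla)$ for every $k$. We denote the dual Verma module and the simple module by $M_k(\hla)^\vee$ and $L_k(\hla)$, and we omit $k$ when it is $0$ or is fixed in an argument.

Let $\Sigma$ be the set of weights of a finite direct sum of modules $M_k(\hla)$. Let $\OO_k^\Sigma$ be the category of modules with weights in $\Sigma$, and $\OO_k=\bigcup_\Sigma\OO_k^\Sigma$. The following facts are standard (cf.~\cite{RW,Fi}). The category $\OO_k^\Sigma$ has a set of projective generators with finite Verma flags, compatible with base change. BGG reciprocity holds over fields and complete local rings. Over a field, $\Ext$ groups in $\OO_k^\Sigma$ agree with those in the category of all graded modules, and
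\[
\Ext^*(M_k(\hnu),X)=H^*(\hn_k^+,X)_{\hnu},\qquad \Ext^*(X,M_k(\hnu)^\vee)=H_*(\hn_k^-,X)_{\hnu}^* .
\]
We put $D(\OO_k)=\bigcup_\Sigma D(\OO_k^\Sigma)$, with unbounded complexes allowed.

\begin{lem}\label{lem:devissage}
Each $X\in D(\OO_k^\Sigma)$ is represented by a complex with an exhaustive increasing filtration with subquotients $M_k(\hnu)\otimes_BG_{\hnu}$ $(\hnu\in\Sigma)$, where $G_{\hnu}$ is a complex computing $H_*(\hn_k^-,X)_{\hnu}$.
\end{lem}

\begin{proof}
Only finitely many elements of $\Sigma$ lie above a given one, so we can list $\Sigma$ as $\hnu_1,\hnu_2,\dots$ with larger weights first. Resolve $X$ by direct sums of projective generators. Filter the resolution by the submodules generated by the weight spaces $\hnu_1,\dots,\hnu_j$.
\end{proof}

We say that $X$ is \emph{built from} those $M_k(\hnu)$ for which $H_*(\hn_k^-,X)_{\hnu}\ne0$.

Call a triple $(\al,m,n)$ \emph{admissible} if $\al\in\Phi^+$, $\al/2\notin\Phi^+$, $m\in\N$, $n\in\Z+\frac12(m-1)|\al|$, and $m=1$ when $\al$ is isotropic. Put
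\[
\ell_{\al,m,n}(\la)=2(\la+\tau+\rho,\al)-m(\al,\al)+2n\tk=\tfrac1m\big(C(\hla)-C(\hla-m(\al+n\delta))\big).
\]
For fixed $\la$, a height one prime $\p\subset R$ contains at most one of these affine linear functions, and is then generated by it. Up to a unit, the determinant of $M_k(\hla)\to M_k(\hla)^\vee$ in weight $\hla-\eta$ is
\begin{equation}\label{eq:det}
\prod_{\gamma>0}\ \prod_{m\in\N}\big(C(\hla)-C(\hla-m\gamma)\big)^{(-1)^{(m-1)|\gamma|}\dim\hg_\gamma\,\dim U(\hn_k^+)_{\eta-m\gamma}} .
\end{equation}
This is Kac's formula \cite{K}; see \cite[Section 4]{Go}. Its proof by the Casimir operator applies unchanged to $\gl(m|n)$. The imaginary roots contribute units. After cancellation, the other factors are $C(\hla)-C(\hla\mp m(\al+n\delta))$, where $(\al,m,n)$ is admissible and $\pm(\al+n\delta)$ has positive degree.

Finally let $B=\CC$. The category $\OO_\ka$ is the direct summand of $\OO_0$ on which the Casimir operator is locally nilpotent; the other summands are obtained from it by shifting the energy. In $\OO_\ka$, and in its analogue for any $k$, a highest weight is determined by its finite part $\la$, since its energy is the conformal weight
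\[
c(\la)=(\la,\la+2\rho)/2\ka .
\]
We then write $M(\la)$, $L(\la)$, and so on.

\section{The quantum supergroup $U_\ka$}\label{sec:quantum}

Let $A=\CC\{\hbar\}\subset R$ and $K=\Frac A$. Put $q^s=\exp(\pi\sqrt{-1}\,s/\tk)$ and $q_{\beta,\beta'}=(-1)^{|\beta||\beta'|}q^{(\beta,\beta')}$. As in \cite[Chapter 1]{Lu}, let $'\ff$ be the free $K$-algebra on generators $\theta_i$ of degree $\al_i$. Let $r:{}'\ff\to{}'\ff\otimes{}'\ff$ be the homomorphism with $r(\theta_i)=\theta_i\otimes1+1\otimes\theta_i$, where $(1\otimes u)(u'\otimes1)=q_{\beta,\beta'}\,u'\otimes u$ for $u,u'$ of degrees $\beta,\beta'$. There is a symmetric bilinear form with $\langle1,1\rangle=1$, $\langle\theta_i,\theta_j\rangle=\delta_{ij}$ and $\langle uu',u''\rangle=\langle u\otimes u',r(u'')\rangle$. The quotient $\ff$ by its radical is one half of the quantum supergroup of $\g$. It has an orthogonal PBW basis, and $\dim\ff_\beta=\PP(\beta)$ \cite{Ya}.

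A \emph{dual pair} is a pair $(\La^+,\La^-)$ of graded $A$-subalgebras of $\ff$, both containing all $\theta_i$, such that $\La^+_\beta$ and $\La^-_\beta$ are mutually dual lattices in $\ff_\beta$ for each $\beta$. By duality $r(\La^\pm)\subset\La^\pm\otimes\La^\pm$.

\begin{prop}\label{prop:form}
There is exactly one dual pair with the following property. If $\beta>0$ is not a simple root and $\pm c(-\beta)\notin\N$, then $\La^\pm_\beta$ is spanned by products of elements of $\La^\pm$ of smaller degree.
\end{prop}

Uniqueness follows by induction on $\beta$, because the condition applies to at least one sign. Existence will be proved at the end of Section~\ref{sec:equiv}. Until then, the following constructions are applied to an arbitrary dual pair.

Consider the algebra over $R[\hbar^{-1}]$ generated by weight idempotents $1_\mu$ $(\mu\in\h^*)$ and by $E_i,F_i$ of weights $\pm\al_i$, subject to
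\begin{equation}\label{eq:EF}
(E_iF_j-q_{\al_i,\al_j}F_jE_i)1_\mu=\delta_{ij}\big(1-q^{-2(\mu+\tau,\al_i)}\big)1_\mu ,
\end{equation}
and to the requirement that $\theta_i\mapsto F_i$ define a homomorphism $u\mapsto u^-$ on $\ff$ and $\theta_i\mapsto E_i$ an anti-homomorphism $u\mapsto u^+$. Replacing $1_\mu E_i$ by $q^{(\mu+\tau,\al_i)}1_\mu E_i$ turns \eqref{eq:EF} into the familiar $[E_i,F_j]=\delta_{ij}(K_i-K_i^{-1})$. The commutation rule of the Drinfeld double (cf.~\cite[3.1.7]{Lu}) has the form
\[
u^+w^-1_\mu=\sum(\text{unit of }R)\,\langle u_{(1)},w_{(1)}\rangle\langle u_{(3)},Sw_{(3)}\rangle\,w_{(2)}^-u_{(2)}^+1_\mu ,
\]
where the antipode $S$ preserves $\La^-$. Hence the elements $w^-u^+1_\mu$ with $w\in\La^-$ and $u\in\La^+$ span an $R$-algebra $U_R$ with a triangular decomposition. Let $U$ be its specialization to $\CC$, with halves $U^\pm$. \emph{We write $U_\ka$ for $U$ when the pair is that of Proposition~\ref{prop:form}.} All $U$-modules are weight modules.

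\begin{example}\label{ex:gl}
Let $\ka=\ell/d$ in lowest terms.

(1) Let $\g$ be a Lie algebra, with the form positive and integral on the root lattice, and let $|\ell|>(\rho,\rho)$. Since $(\beta,\beta-2\rho)\ge-(\rho,\rho)$, a non-zero integer $c(-\beta)$ has the sign of $\ka$. So one of $\La^\pm$ is generated by the $\theta_i$, and the other is its dual. These are the De Concini--Kac and Lusztig forms, and $U_\ka$ is a mixed quantum group as in \cite{Ga1}.

(2) Let $\g=\gl(m|n)$ with the supertrace form and the distinguished simple roots, and let $\ell\ge2$, $d>0$. Then $\La^+$ is generated by all $\theta_i$ and the divided powers $\theta_i^{(s)}$ belonging to $\gl(m)$, while $\La^-$ is generated by all $\theta_i$ and the divided powers belonging to $\gl(n)$. Indeed, $c(-s\al_i)=s(s-1)(\al_i,\al_i)/2\ka$ shows that $\La^\pm$ contain these elements. The two algebras so generated already contain mutually dual lattices, by the orthogonal PBW basis.
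\end{example}

The Verma module $\Delta(\la)$ is free over $\La^-$ on a highest weight vector. The coVerma module $\nabla(\la)$ is the graded dual of the right Verma module. We identify the latter with $\La^+\otimes_AR$ through $u\mapsto1_\la u^+$. Then $E_i$ acts on it by $u\mapsto\theta_iu$. By \eqref{eq:EF}, $F_i$ acts on $u$ of degree $\beta$ by
\begin{equation}\label{eq:partial}
\partial_iu={}_ir(u)-q^{-2(\la+\tau,\al_i)}\,q_{\beta-\al_i,\al_i}\,r_i(u),
\end{equation}
where $\theta_i\otimes{}_ir(u)$ and $r_i(u)\otimes\theta_i$ are the indicated components of $r(u)$. Over $\CC$, Shapiro's lemma gives
\begin{equation}\label{eq:shapiro}
\Ext^*_U(\Delta(\la),Z)=\Ext^*_{U^+}(\CC,Z)_\la,\qquad \Ext^*_U(Z,\nabla(\la))=\Tor_*^{U^-}(\CC,Z)_\la^* .
\end{equation}
Both groups depend only on the part of $Z$ of weights $\ge\la$, and $\RHom(\Delta(\la),\nabla(\mu))=\delta_{\la\mu}\CC$.

Put $\PP_{\al,m}(\beta)=\PP(\beta-m\al)$ if $\al$ is non-isotropic, and $\PP_{\al,1}(\beta)=\sum_{j\ge1}(-1)^{j-1}\PP(\beta-j\al)$ if $\al$ is isotropic. By the formula of Heckenberger and Yamane \cite{HY}, the determinant of $\Delta(\la)\to\nabla(\la)$ in weight $\la-\beta$ is
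\begin{equation}\label{eq:qdet}
\prod_{\al,m}\big(1-q^{-\ell_{\al,m,n}(\la)}\big)^{\PP_{\al,m}(\beta)}
\end{equation}
up to a factor in $K^\times$. Here we take one admissible triple for each $(\al,m)$, and the choice of $n$ is immaterial. The factor is in fact a unit of $A$. For by \eqref{eq:partial} the map is a polynomial in the $q^{-2(\la+\tau,\al_i)}$ whose constant term is the perfect pairing of $\La^-_\beta$ with $\La^+_\beta$.

\section{Wakimoto modules}\label{sec:wak}

Let $\M$ be the free field vertex superalgebra generated by $a_\al(z)=\sum a_{\al,n}z^{-n-1}$ and $a^*_\al(z)=\sum a^*_{\al,n}z^{-n}$ $(\al\in\Phi^+)$, of parity $|\al|$, with $[a_{\al,m},a^*_{\al,n}]=\delta_{m,-n}$. The modes have weights $\al+n\delta$ and $-\al+n\delta$. Let $b_h(z)$ $(h\in\h)$ be Heisenberg fields for the form $\tk(\ ,\ )$, and let $\pi_\la$ be their Fock module of highest weight $\la+\tau$. Let $V_i(z):\pi_\la\to\pi_{\la-\al_i}$ be the usual exponential vertex operator. It satisfies $[b_{h,m},V_i(z)]=-\al_i(h)z^mV_i(z)$ and $V_i(z)V_j(w)=(z-w)^{(\al_i,\al_j)/\tk}:\!V_i(z)V_j(w)\!:$.

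We use the free field realization in the following form. It is due to Feigin and Frenkel for Lie algebras \cite{FF,Fr}; for Lie superalgebras see \cite{Ra,W}. Dots stand for terms containing some $a^*$.

\begin{prop}\label{prop:free}
There is a weight preserving homomorphism from the universal affine vertex superalgebra to $\M\otimes\pi_0$, polynomial in the level, with $e_\al\mapsto a_\al+\cdots$ and $h\mapsto b_h+\cdots$. There is a second action of $\n[t,t^{-1}]$ on $\M$, by fields $e^R_\al=\pm a_\al+\cdots$. The commutator of any element of $\hg$ with a screening current $S_i(z)=e^R_{\al_i}(z)V_i(z)$ is a total derivative in $z$.
\end{prop}

For odd $\al_i$ we include the parity operator of $\M$ in $S_i(z)$, so that the last statement concerns ordinary commutators. By weights, $e_\al$ and $h-b_h$ do not involve $b$. Each term of a negative root vector $f_\al$ contains some $a^*$ or its derivative, and at most one of the fields $a,b$. Give the modes of $a$ \emph{order} $1$, those of $a^*$ order $-1$, and the non-zero modes of $b$ order $\pm1$, with opposite signs for positive and negative modes. Then:
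\begin{equation}\label{eq:order}
\text{$e_{\al,n}-a_{\al,n}$, \ $h_n-b_{h,n}$ \ and \ $f_{\al,n}$ \ are sums of operators of order $\le0$.}
\end{equation}

Let $\M_k$ be the simple Fock module over $\M$ generated by a vector killed by all modes of positive degree in the $k$th alcove. The Wakimoto module $W_k(\hla)=\M_k\otimes\pi_\la$ has the character of $M_k(\hla)$; the normalization of its highest weight follows from part (1) of the next lemma. There are canonical maps $M_k(\hla)\to W_k(\hla)\to M_k(\hla)^\vee$, which are isomorphisms over $\Frac R$.

Let $\gamma$ be the root crossed between $k$ and $k+1$. If $\gamma$ is isotropic, let $T$ be the identity functor. Otherwise let $e$ be the even root vector of weight $\gamma$ or $2\gamma$, and let $TX$ be the cokernel of $X\to X[e^{-1}]$. The functor $T$ is right exact, and it is exact on modules without $e$-torsion. These include Verma modules and, by \eqref{eq:order}, Wakimoto modules.

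\begin{lem}\label{lem:twist}\mbox{}
\begin{itemize}
\item[(1)] $TW_k(\hla)\cong W_{k+1}(\hla)$.
\item[(2)] $TM_k(\hla)$ lies in $\OO_{k+1}$ and is built from modules $M_{k+1}(\hla-j\gamma)$ with $j\in\Z_+$.
\item[(3)] Over a field, $T$ induces $\Ext^*(X,Y)\cong\Ext^*(TX,TY)$ for $X,Y\in\OO_k$ without $e$-torsion.
\end{itemize}
\end{lem}

\begin{proof}
(1) If $\gamma$ is isotropic, $\M_k$ and $\M_{k+1}$ differ by one pair of odd modes and are isomorphic. Otherwise $\ad e$ is nilpotent on each field $y(z)$ of $\M$, by weights. The formula
\[
y(z)e^jv=\sum_l(-1)^l\tbinom jl\,e^{j-l}\,\big((\ad e)^ly(z)\big)v\qquad(j\in\Z,\ v\in\M_k)
\]
makes $\M_k[e^{-1}]$ an $\M$-module, since each axiom becomes a polynomial identity in $j$ which holds for $j\gg0$. As $\M_k$ is free over $\CC[e]$, the module $T\M_k$ has the character of $\M_{k+1}$, with highest weight moved by $\sigma_{k+1}-\sigma_k$. Its highest weight vector gives a non-zero map from the simple module $\M_{k+1}$, which must be an isomorphism.

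(2) The wall defines a parabolic subalgebra with a Levi factor of rank one. Both $M_k(\hla)$ and $TM_k(\hla)$ are induced from modules over this Levi factor. For $TM_k(\hla)$ that module has weights in $\hla-\Z_+\gamma$, and its homology in rank one is $H_*(\hn^-_{k+1},TM_k(\hla))$.

(3) Assume that $\gamma$ is non-isotropic, and work with all graded modules. Localization is exact and kills $TX$, so $\Ext^*(TX,Y[e^{-1}])=0$. Let $P_{\hnu}$ be the projective module representing the weight space $\hnu$. Then $P_{\hnu}[e^{-1}]$ is an increasing union of modules $P_{\hnu-j\gamma}$ with $j\to\infty$, and $Y_{\hnu-j\gamma}=0$ for large $j$. Hence $\Ext^*(P_{\hnu}[e^{-1}],Y)=0$, and so $\Ext^*(X[e^{-1}],Y)=0$. The long exact sequences give $\Ext^i(X,Y)\cong\Ext^{i+1}(TX,Y)\cong\Ext^i(TX,TY)$, and up to sign the composite is the map induced by $T$.
\end{proof}

Say that $\eta$ has \emph{type $\pm$} in the $k$th alcove if it is a non-empty sum of positive roots whose finite parts lie in $\pm\Phi^+$.

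\begin{lem}\label{lem:homology}
Let $B$ be a field. Apart from the class of the highest weight vector, $H_*(\hn_k^-,W_k(\hla))$ has only weights $\hla-\eta$ with $\eta$ of type $+$, and $H^*(\hn_k^+,W_k(\hla))$ has only weights $\hla-\eta$ with $\eta$ of type $-$. In both cases $C(\hla-\eta)=C(\hla)$ in $B$.
\end{lem}

\begin{proof}
Give order $1$ to those modes $b_{h,n}$ for which $h_n$ lies in the Lie superalgebra under consideration. Filter the standard complex by order plus homological degree. Its weight spaces are finite-dimensional. By \eqref{eq:order}, the associated graded complex is the Koszul complex of an abelian superalgebra in which $e_{\al,n}$, $h_n$, $f_{\al,n}$ act by $a_{\al,n}$, $b_{h,n}$, $0$.

For $\hn_k^-$ its homology is the tensor product of the super exterior algebra on the $f_{\al,n}\in\hn_k^-$ and the super symmetric algebra on the creation modes of $a^*$. For $\hn_k^+$ we use $\tk\ne0$. The cohomology is the tensor product of the super exterior algebra on the duals of the $f_{\al,n}\in\hn_k^+$ and the super symmetric algebra on the creation modes of $a$. These have the stated weights. The last assertion follows from the action of the Casimir operator.
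\end{proof}

Now let $\p\subset R$ be a height one prime, let $B$ be the completion of $R_\p$, and let $\varpi$ be a uniformizer. For a homomorphism $\psi:W_k(\hla)/\varpi\to W_k(\hmu)/\varpi$ put
\[
E_\psi=\{(v,v')\in W_k(\hla)\oplus W_k(\hmu)\mid \psi(v)=v' \bmod\varpi\}.
\]

\begin{lem}\label{lem:codim}
Every indecomposable projective module in $\OO_k^\Sigma$ over $B$ is of one of the following kinds:
\begin{itemize}
\item[(a)] a Wakimoto module;
\item[(b)] a module $E_\psi$, where $\psi$ spans its $\Hom$ space and $\hla-\hmu=m(\al+n\delta)$ for an admissible triple with $\ell_{\al,m,n}(\la)\in\p$;
\item[(c)] the kernel of a surjection from such an $E_\psi$ onto a Verma module.
\end{itemize}
Only {\rm(a)} occurs for $\p=(\hbar)$. If $\hla,\hmu$ are as in {\rm(b)} and $\al+n\delta$ has positive degree, then $W_k(\hla)/M_k(\hla)\cong L_k(\hmu)$.
\end{lem}

\begin{proof}
Fix a block. If no factor of \eqref{eq:det} lies in $\p$, then its Verma modules are projective and equal to Wakimoto modules. This is always so for $\p=(\hbar)$. Otherwise $\p$ determines $\al$ and $n$, and the weights of the block form a string with step $m(\al+n\delta)$. The string has two elements if $\al$ is non-isotropic, and is infinite in both directions otherwise.

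Let $\hnu'<\hnu$ be consecutive. We claim that $M(\hnu)^\vee/M(\hnu)\cong L(\hnu')$. If $\al$ is non-isotropic, then by \eqref{eq:det} the lengths of the weight spaces of this quotient are given by $\ch M(\hnu')=\ch L(\hnu')$. If $\al$ is isotropic, they are given by $N(\hnu')=\ch M(\hnu')/(1+e^{\hnu'-\hnu})$. This implies $\ch L(\hnu')\le N(\hnu')$ and $\ch L(\hnu)\ge\ch M(\hnu)-N(\hnu')=N(\hnu)$. Both inequalities hold along the whole string, so they are equalities, and the claim follows.

By BGG reciprocity, an indecomposable projective is a Verma module or a non-split extension of $M(\hnu')$ by $M(\hnu)$. The group of such extensions is cyclic and is killed by the uniformizer $C(\hnu)-C(\hnu')$. So the non-split extension is unique, and it is the fibre product over the non-zero map $M(\hnu')/\varpi\to M(\hnu)/\varpi$.

If $\al+n\delta$ has negative degree, then no difference of weights in the block has type $+$. By Lemma~\ref{lem:homology} we have $W=M$ in this block, and we are in case (a) or (b). If it has positive degree, we have $W=M^\vee$ for the same reason. Take $\psi:W(\hnu)/\varpi\to W(\hnu')/\varpi$ with image $L(\hnu')$. The second projection of $E_\psi$ has image $M(\hnu')$ and kernel $M(\hnu)$, and it does not split. So $E_\psi$ is the non-split extension, and $M(\hnu)$ is of kind (c). A Verma module at the bottom of a string is of kind (a).
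\end{proof}

\section{Whittaker coinvariants}\label{sec:whit}

Choose $h_\circ\in\h$ with $\al_i(h_\circ)=1$ for all $i$. Let $\m_k\subset\hn_k^-$ be the subalgebra spanned by $t^{-1}\h[t^{-1}]$, the root vectors of $\n[t,t^{-1}]$ of degree $<0$, and those of $\n^-[t,t^{-1}]$ of degree $<-1$. Thus $\m_0=t^{-1}\g[t^{-1}]$. Let $\chi$ be the character of $\m_k$ with $\chi(h_{-1})=\tk(h_\circ,h)$ which vanishes on all other root spaces. Define
\[
\F_k(X)=X\big/\textstyle\sum_{y\in\m_k}(y-\chi(y))X,\qquad \F=\F_0 .
\]
This is a right exact functor, and $\F_k(X)$ is graded by $\h^*$. Verma modules are free over $\m_k$, hence acyclic for $\F_k$. By the PBW theorem, $\F_k(M_k(\hla))_{\la-\beta}$ is free of rank $\PP(\beta)$. The next lemma is a version of the exchange of roots familiar from the theory of Whittaker models.

\begin{lem}\label{lem:exchange}
There is an isomorphism of functors $\F_{k+1}T\cong\F_k$ on $\OO_k$. For $X$ without $e$-torsion it extends to $\LF_{k+1}(TX)\cong\LF_k(X)$.
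\end{lem}

\begin{proof}
By resolving $X$, it suffices to show the following for $X$ with a Verma flag: $TX$ is acyclic, and $\F_{k+1}(TX)\cong\F_k(X)$ naturally. The subalgebra $\m_*=\m_k\cap\m_{k+1}$ is an ideal of the subalgebra $\m_k+\m_{k+1}$, which preserves $\chi|_{\m_*}$. Modulo $\m_*$, the algebra $\m_k$ is spanned by the root vectors $e_{\gamma'}$ with $\gamma'\in\{\gamma,2\gamma\}$, and $\m_{k+1}$ is spanned by the root vectors $f_{\gamma'}$ of weights $-\gamma'-\delta$. Let $H$ be the $(\m_*,\chi)$-coinvariants of $X$. Each bracket $[e_{\gamma'},f_{\gamma'}]$ acts on $H$ by a unit, since $h_\circ$ is regular. By the PBW theorem $TX$ is free over $\m_*$, and its coinvariants are $TH$.

If there is an even pair $(e,f)$, it generates a Weyl algebra, and $e$ is locally nilpotent on $TH$. Hence $TH=\CC[f]\otimes\ker e$, and $e^{-1}$ identifies $H/eH$ with $\ker e$. So the $f$-homology of $TH$ is $H'=H/eH$, in degree zero. If there is no even pair, put $H'=H$. If there is an odd pair $(e_1,f_1)$, it generates a Clifford algebra acting on $H'$. Then $H'$ is free over $\CC[f_1]/(f_1^2)$, and $e_1$ induces $H'/e_1H'\cong H'/f_1H'$. Combining the two steps gives the result. The isomorphism shifts weights by $\sigma_{k+1}-\sigma_k$, as our conventions require.
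\end{proof}

\begin{prop}\label{prop:acyclic}
Over $R$, the module $W_k(\hla)$ is acyclic for $\F_k$, and $\F_k(W_k(\hla))_{\la-\beta}$ is free of rank $\PP(\beta)$. The map $\F_k(M_k(\hla))_\la\to\F_k(W_k(\hla))_\la$ is an isomorphism. The same therefore holds over any $B$.
\end{prop}

\begin{proof}
Let $X$ be the cone of $M_k(\hla)\to W_k(\hla)$. In each weight, $H_*(\hn_k^-,X)$ is computed by a finite complex of free $R$-modules, so it vanishes if it vanishes over $\CC$. By Lemma~\ref{lem:homology}, $X$ is built from modules $M_k(\hla-\beta'-n\delta)$, where $\beta'>0$, the degree of $\beta'+n\delta$ is positive, and $n$ is determined by $\la$ and $\beta'$. This proves the statement about the weight $\la$. By \eqref{eq:far}, no $\beta'\le\beta$ occurs if $k\ll0$. Then $\LF_k(X)_{\la-\beta}=0$, which proves the first assertion in weight $\la-\beta$ for such $k$. Lemmas~\ref{lem:twist}(1) and~\ref{lem:exchange} extend it to all $k$.
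\end{proof}

\section{Screening operators}\label{sec:screen}

In this section $k=0$, and we write $W(\la)$ without regard to the energy shift. Let $\xi_0$ be the functional on $W(\mu)$ which is $1$ on the highest weight vector, is killed on the right by the creation modes of $\M$, and satisfies $\xi_0b_{h,-n}=\chi(h_{-n})\xi_0$ for $n>0$. Let $\NN(\mu)$ be the right module over the free fields generated by $\xi_0$. It is a polynomial superalgebra in the $a_{\al,n}$ $(n\ge0)$ and the $a^*_{\al,n},b_{h,n}$ $(n>0)$.

\begin{lem}\label{lem:cyclic}
We have $\xi_0y=\chi(y)\xi_0$ for $y\in\m_0$. Over $\CC$, the vector $\xi_0$ generates $\NN(\mu)$ as a $\hg$-module.
\end{lem}

\begin{proof}
When a normally ordered monomial is applied to $\xi_0$, each factor $a(z)$ or $a^*(z)$ contributes only negative powers of $z$. A factor $b_h(z)$ contributes $\chi(h_{-1})$ and negative powers. This gives the first claim.

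Filter $\NN(\mu)$ by energy. The operators $e_{\al,n}$ $(n\ge0)$ and $h_n$ $(n>0)$ raise the energy by $n$, and their terms of highest order are $a_{\al,n}$ and $b_{h,n}$. Since $[e_\al,f_\al]$ is proportional to the element $h_\al$ dual to $\al$, the part of $f_\al$ involving $b$ is a non-zero multiple of $b_{h_\al}a^*_\al$ plus terms of higher degree in $a^*$. As $b_{h,-1}$ acts by $\chi(h_{-1})$ plus a derivation, $f_{\al,n}$ $(n\ge0)$ raises the energy by at most $n+1$. The term of highest order in its component of energy $n+1$ is a non-zero multiple of $a^*_{\al,n+1}$. These leading terms generate the polynomial superalgebra. The pieces of fixed weight and energy are finite-dimensional, so induction on energy and order proves the second claim.
\end{proof}

Write $\beta=\al_{i(1)}+\dots+\al_{i(n)}$, and let $S_\beta\subset S_n$ be the stabilizer of the colouring $i(\cdot)$. We call $S_\beta$-invariant functions \emph{symmetric}. Let $\Omega_\beta$ be the $\CC$-span of the correlation functions
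\[
\omega(z)=\xi\big(e^R_{\al_{i(1)}}(z_1)\cdots e^R_{\al_{i(n)}}(z_n)v\big),
\]
where $v\in\M$ and $\xi$ is in the graded dual of $\M$. They are rational, with poles at $z_j=0$ and at most simple poles at $z_j=z_l$. Permuting the fields by $\sigma\in S_n$ multiplies $\omega$ by the Koszul sign $\epsilon_\sigma$. Let $\Sym$ be the average over $S_\beta$ with these signs. If $\beta=\beta'+\beta''$, we assign the first $p$ variables to $\beta'$ and the rest to $\beta''$.

\begin{lem}\label{lem:forms}\mbox{}
\begin{itemize}
\item[(1)] $\Omega_\beta$ is non-zero and is stable under multiplication by symmetric Laurent polynomials.
\item[(2)] If $\omega'\in\Omega_{\beta'}$ and $\omega''\in\Omega_{\beta''}$, then $\Sym(\omega'\omega'')\in\Omega_\beta$.
\item[(3)] If $\omega\in\Omega_\beta$, then $\omega\prod_{j\le p<l}(z_j-z_l)\in\Omega_{\beta'}\otimes\Omega_{\beta''}$. If $\omega$ is a correlation function of $v$, the second factors can be taken to be correlation functions of $v$ times symmetric polynomials.
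\end{itemize}
\end{lem}

\begin{proof}
(1) The product of the fields $e^R$ is non-zero, as its term of highest order shows. Commuting it with the modes of the fields $\sum_\al\al(h):\!a^*_\al a_\al\!:$ multiplies it by $\pm\sum_j\al_{i(j)}(h)z_j^m$ $(m\in\Z)$. These sums generate the symmetric Laurent polynomials.

(2) Order the PBW monomials of $U(\n[t,t^{-1}])_\beta$ as $y_-y_+$, with the negative modes on the left. A matrix coefficient of $\M$ vanishes on all but finitely many of them. Conversely, given $y_-y_+$, let $v$ be the monomial in $a^*$ dual to $y_+$, and let $\xi$ extract the monomial in $a$ corresponding to $y_-$. By order, this matrix coefficient vanishes on shorter PBW monomials, and among those of the same length it is non-zero only on $y_-y_+$. Lengths are at most $n$, so the matrix coefficients span all finitely supported functionals. These are closed under the product dual to the coproduct, which proves (2).

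(3) Insert a homogeneous basis of $\M$ after the $p$th field. Each total degree in $z_{p+1},\dots,z_n$ receives finitely many terms. After multiplication by $\prod(z_j-z_l)$, only finitely many total degrees remain. Now use (1).
\end{proof}

Put $z=\zeta^2$ with $\im\zeta>0$, and let $\Gamma_\varepsilon$ be the parabola $\im\zeta=\varepsilon$, with coordinate $x=\re\zeta$. It encloses the positive real axis. For a word $u=\theta_{i(1)}\cdots\theta_{i(n)}$, $\xi\in\NN(\la-\beta)$ and $v\in W(\la)$, put
\[
Q_u(\xi,v)=\int_{\Gamma_{\varepsilon_1}\times\dots\times\Gamma_{\varepsilon_n}}\xi\big(S_{i(1)}(z_1)\cdots S_{i(n)}(z_n)v\big)\,dz\qquad(\varepsilon_1>\dots>\varepsilon_n>0),
\]
and extend linearly in $u$. The integrand is $\omega\Psi\Upsilon_\la$, where $\omega\in\Omega_\beta\otimes R$ depends on $(\xi,v)$, and
\[
\Psi=\prod_{j<l}(z_j-z_l)^{s_{jl}},\qquad s_{jl}=\frac{(\al_{i(j)},\al_{i(l)})}{\tk},\qquad \Upsilon_\la=\prod_jz_j^{-(\la+\tau,\al_{i(j)})/\tk}e^{-z_j}.
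\]
The branches are fixed by taking the arguments of $\zeta_j$ and $\zeta_j\pm\zeta_l$ $(j<l)$ in $(0,\pi)$. The integral converges, is independent of the $\varepsilon_j$, and is holomorphic in $(\tau,\hbar)$ wherever $\tk\ne0$. By Proposition~\ref{prop:free} and Stokes' theorem, $Q_u(\xi y,v)=Q_u(\xi,yv)$ for $y\in\hg$. Therefore
\[
\phi_u:=Q_u(\xi_0,\cdot)\ \text{ is a functional on }\ \F(W(\la))_{\la-\beta}.
\]

We now move all contours onto one parabola $\Gamma=\Gamma_\varepsilon$. For $\sigma\in S_n$, let $\Psi_\sigma$ be $\Psi$ with the variables taken in the order $\sigma1,\dots,\sigma n$. For $u\in{}'\ff_\beta$, let $u_\sigma$ be the coefficient of $\theta_{i(\sigma1)}\cdots\theta_{i(\sigma n)}$ in $u$. For any rational function $\omega$ with the poles described above, put
\[
D_u(\omega)=|S_\beta|^{-1}\sum_{\sigma\in S_n}\epsilon_\sigma u_\sigma\,\mathrm{bv}(\Psi_\sigma\,\omega\,dz),
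\]
where $\mathrm{bv}$ is the boundary value on $\Gamma^n$ from the domain $\im\zeta_{\sigma1}>\dots>\im\zeta_{\sigma n}$. This is a tempered distribution on $\Gamma^n\cong\RR^n$, meromorphic in $\hbar$ at $0$. Its values on symmetric functions depend only on $\Sym\omega$, and it is symmetric if $\omega\in\Omega_\beta$. Moreover $Q_u(\xi,v)=\langle D_u(\omega),\Upsilon_\la\rangle$.

Where $x_j>x_l$, moving the $l$th contour outside the $j$th multiplies the integrand by $q_{\al_{i(j)},\al_{i(l)}}$. This is the rule defining the multiplication in $'\ff\otimes{}'\ff$. Hence on the open set where $x_j>x_l$ for all $j\le p<l$ we have
\begin{equation}\label{eq:factor}
D_u(\omega'\omega'')=\frac{|S_{\beta'}||S_{\beta''}|}{|S_\beta|}\prod_{j\le p<l}(z_j-z_l)^{s_{jl}}\sum D_{u'}(\omega')\otimes D_{u''}(\omega''),
\end{equation}
where $\sum u'\otimes u''$ is the component of $r(u)$ of degree $(\beta',\beta'')$.

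\begin{lem}\label{lem:moments}
Let $D$ be a tempered distribution on $\Gamma^n$ multiplied by $\prod_jz_j^{t_j}e^{-z_j}$, where $t_j\in\CC$.
\begin{itemize}
\item[(1)] If $D$ kills all Laurent polynomials, then $D=0$.
\item[(2)] Suppose that $D$ kills all but finitely many monomials with non-negative exponents. Then, for $y_l$ outside $\Gamma$, its value on $\prod_{j,l}(1-z_j/y_l)^{t_{jl}}$ can be computed termwise from the Taylor series in $z$.
\end{itemize}
\end{lem}

\begin{proof}
The Laplace transform $\langle D,e^{-\sum w_jz_j}\rangle$ is holomorphic for $\re w_j>-1$, so it is determined by the moments of $D$.

(1) Treating one variable at a time, we may assume $n=1$. The Cauchy transform $\langle D,(z-y)^{-1}\rangle$ vanishes near $y=0$, because the negative moments vanish. It vanishes for $\re y\ll0$, because the Laplace transform is zero. So it vanishes on both sides of $\Gamma$, and its jump $D$ is zero.

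(2) The Laplace transform is a polynomial, so the claim holds for exponentials. For $\re y\ll0$ and $\re t<0$, the function $(z-y)^t$ is a constant times $\int_0^\infty w^{-t-1}e^{-w(z-y)}dw$. This proves the claim for such parameters, and analytic continuation gives it in general.
\end{proof}

\begin{prop}\label{prop:lattice}
The distributions $D_u(\omega)$, $\omega\in\Omega_\beta$, depend only on the image of $u$ in $\ff_\beta$. Let $\La^+_\beta$ be the set of $u\in\ff_\beta$ for which they are all holomorphic at $\hbar=0$, and let $\La^-_\beta$ be the dual lattice. Then $(\La^+,\La^-)$ is a dual pair, and $u\mapsto\phi_u$ is an isomorphism
\[
\La^+_\beta\otimes_AR\ \xrightarrow{\ \sim\ }\ \F(W(\la))_{\la-\beta}^* .
\]
\end{prop}

\begin{proof}
Let $J$ be the space of $u\in{}'\ff_\beta$ with $D_u(\Omega_\beta)=0$, and define $\La^+_\beta$ at first inside $'\ff_\beta/J$. It contains the words, and it is cut out by integrality of a separating family of linear forms. So it is a lattice. Apply Lemmas~\ref{lem:forms}(1) and~\ref{lem:moments}(1) to the leading Laurent coefficient in $\hbar$. We see that $u\in\La^+$ if and only if $\langle D_u(\omega),e^{-\sum z_j}\rangle\in A$ for all $\omega\in\Omega_\beta$. In particular, $\La^+$ does not depend on $\varepsilon$.

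Suppose that $u\in\La_\beta^+$ and that $\phi_u$ vanishes at $\tau=\hbar=0$. By Lemma~\ref{lem:cyclic}, $Q_u$ vanishes there. By Lemma~\ref{lem:moments}(1), all $D_u(\omega)$ vanish at $\hbar=0$, so $u\in\hbar\La^+$. Thus $u\mapsto\phi_u$ is injective over $\CC$, and $\dim{}'\ff_\beta/J\le\PP(\beta)$ by Proposition~\ref{prop:acyclic}. On the other hand, iterating \eqref{eq:factor} shows that on the chamber $x_1>\dots>x_n$ we have
\[
D_u(\omega)=|S_\beta|^{-1}\langle\theta_{i(1)}\cdots\theta_{i(n)},u\rangle\,\Psi\,\omega\,dz .
\]
So $J$ lies in the radical of the form, which has codimension $\PP(\beta)$. Hence $J$ equals the radical, and $u\mapsto\phi_u$ is an isomorphism by Nakayama's lemma.

Next let $u'\in\La^+_{\beta'}$, $u''\in\La^+_{\beta''}$ and $\omega\in\Omega_\beta$. Place the contours of $u'$ on $\Gamma_2$ and those of $u''$ on $\Gamma_1$. By Lemma~\ref{lem:forms}(3), $\langle D_{u'u''}(\omega),e^{-\sum z_j}\rangle$ is a finite sum of values of distributions $D_{u'}(\omega')\otimes D_{u''}(\omega'')$ on the Schwartz function $\prod_{j\le p<l}(z_j-z_l)^{s_{jl}-1}e^{-\sum z_j}$. It lies in $A$, so $\La^+$ is a subalgebra. Clearly $\La^+_{\al_i}=A\theta_i$.

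It remains to show that $r(\La^+)\subset\La^+\otimes\La^+$. Let $u\in\La^+_\beta$. For every Laurent polynomial $g$ we have $\Sym(g\omega'\omega'')\in\Omega_\beta$, by Lemma~\ref{lem:forms}(1),(2). So $D_u(\omega'\omega'')$ is holomorphic at $\hbar=0$, by Lemma~\ref{lem:moments}(1). By \eqref{eq:factor},
\[
\sum\langle D_{u'}(\omega'),g'\rangle\,\langle D_{u''}(\omega''),g''\rangle\in A
\]
for all test functions $g'$, $g''$ with compact supports in $\{\text{all }x_j>0\}$ and $\{\text{all }x_l<0\}$. It now suffices to see that the functionals in each factor generate the $A$-dual of $\La^+_{\beta'}$, respectively $\La^+_{\beta''}$. Equivalently, they must separate points modulo $\hbar$. For $u'\in\La^+$, the distribution $D_{u'}(\omega')|_{\hbar=0}$ is a finite sum of real analytic functions times distributions invariant under simultaneous translation of the $x_j$. Its value on the translates of a compactly supported function is therefore analytic in the translation parameter. So it vanishes if it vanishes on $\{\text{all }x_j>0\}$, and likewise for negative $x_j$. This completes the proof.
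\end{proof}

\begin{lem}\label{lem:natural}
Work over $\CC$, with arbitrary $\la$ and $\ka\ne0$. Let $\psi:W(\la)\to W(\la-\beta)$ be a homomorphism, where $\beta>0$. Suppose that $\phi_1\psi=\phi_\vartheta$ for a linear combination $\vartheta$ of words of degree $\beta$. Then:
\begin{itemize}
\item[(1)] $\phi_u\psi=\phi_{u\vartheta}$ for every word $u$;
\item[(2)] $\partial_{i(n)}\cdots\partial_{i(1)}\vartheta=0$ whenever $\sum_j\al_{i(j)}=\beta$.
\end{itemize}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:cyclic},
\begin{equation}\label{eq:psi}
\xi(\psi v)=Q_\vartheta(\xi,v)\qquad\text{for all }\xi\in\NN(\la-\beta).
\end{equation}
Take $v$ in $\M\otimes|\la\rangle$, where $|\la\rangle$ is the highest weight vector of $\pi_\la$; such vectors span $\F(W(\la))$. Replacing $\xi$ by $\xi b_{h,m}$ $(m>0)$ multiplies the integrand by $-\sum_j\al_{i(j)}(h)z_j^m$. A product of these modes of large total degree kills $\psi v$. Hence $D_\vartheta(\omega)\Upsilon_\la$ satisfies the hypothesis of Lemma~\ref{lem:moments}(2) whenever $\omega$ is a correlation function of $v$ times a symmetric polynomial.

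(1) Let $y_1,\dots,y_p$ be the outer variables, belonging to $u$, and let $S(y)$ and $S(z)$ be the two products of screening currents. By Lemma~\ref{lem:forms}(3), $\xi_0(S(y)S(z)v)$ is a finite sum of terms
\[
(\text{function of }y)\cdot\omega(z)\Psi(z)\Upsilon_\la(z)\prod_{j,l}(1-z_j/y_l)^{t_{jl}},
\]
with $\omega$ as above. By Lemma~\ref{lem:moments}(2), the integral over $z$ can be computed termwise from the expansion for $|y_1|\gg\dots\gg|y_p|\gg|z|$. This expansion writes $\xi_0S(y)$ as a formal series with coefficients in $\NN(\la-\beta)$. By \eqref{eq:psi}, the integral over $z$ is $\xi_0(S(y)\psi v)$. Integrating over $y$ gives (1).

(2) Take $v$ and $\omega\ne0$ as above, and multiply $\omega$ by a high power of $\prod_jz_j\prod_{j<l}(z_j-z_l)^2$. Then $D_\vartheta(\omega)\Upsilon_\la$ kills all polynomials, and we may let $\varepsilon\to0$. Folding $x\mapsto z=x^2$ produces an exponentially decreasing function on $\RR_{>0}^n$ with zero moments, which must vanish.

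We compute this function on the chamber $z_1>\dots>z_n$. If $x_1=\sqrt{z_1}$, then $x_1$ is the largest coordinate, and \eqref{eq:factor} replaces $\vartheta$ by ${}_ir(\vartheta)$, where $i=i(1)$. If $x_1=-\sqrt{z_1}$, then it is the smallest, and \eqref{eq:factor} replaces $\vartheta$ by $r_i(\vartheta)$. In the second case the orientation contributes $-1$, and $\arg z_1=2\pi$ contributes $q^{-2(\la,\al_i)}$. The Koszul sign and the equalities $\arg(x_1+x_l)=\pi$ together contribute $q_{\beta-\al_i,\al_i}$. By \eqref{eq:partial}, the sum of the two cases replaces $\vartheta$ by $\partial_i\vartheta$. By induction the function is $\partial_{i(n)}\cdots\partial_{i(1)}\vartheta$ times a non-zero analytic function, and (2) follows.
\end{proof}

\section{The equivalence}\label{sec:equiv}

From now on, $U_R$ and $U$ are defined by the dual pair of Proposition~\ref{prop:lattice}. That proposition and Lemma~\ref{lem:exchange} give isomorphisms of graded $R$-modules
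\begin{equation}\label{eq:FW}
\F_k(W_k(\hla))\cong\F(W(\hla))\cong\nabla(\la).
\end{equation}

\begin{prop}\label{prop:action}
For $k\ge0$, the algebra $U_R$ acts on $\F_k(X)$, naturally in $X\in\OO_k$ over $R$, so that \eqref{eq:FW} is linear. The isomorphism $\F_{k+1}(TX)\cong\F_k(X)$ is linear for $X$ with a finite Verma flag.
\end{prop}

\begin{proof}
Over $\Frac R$, a module $X$ with a finite Verma flag is a direct sum of Wakimoto modules, which are simple. So \eqref{eq:FW} defines a natural action on $\F_k(X)\otimes\Frac R$, compatible with $T$. It suffices to show that it preserves the free $R$-module $\F_k(X)$ when $X$ is a projective generator, for then it extends to all modules by right exactness. Since $R$ is normal, we may check this over the completion at a height one prime $\p$, and use Lemma~\ref{lem:codim}.

Case (a) is clear. Case (c) follows from case (b), since $\F_k$ of the kernel is the intersection of $\F_k(E_\psi)$ with an invariant subspace over the fraction field. In case (b), Proposition~\ref{prop:acyclic} shows that $\F_k(E_\psi)$ is the fibre product of $\nabla(\la)$ and $\nabla(\mu)$ over $\F_k(\psi)$. So we must show that $\F_k(\psi)$ is linear. By Lemma~\ref{lem:twist}, $\psi$ comes from the alcove $k=0$, and we may assume $k=0$.

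Since $\hbar\notin\p$, the words span $\La^+$ over the residue field of $\p$. So $\phi_1\psi=\phi_\vartheta$ for some combination $\vartheta$ of words of degree $m\al$. The residue field consists of meromorphic germs on a hyperplane. Being a map of Verma modules or the dual of one, $\psi$ can be scaled so that its matrix entries are rational functions. We may therefore apply Lemma~\ref{lem:natural} at very general points of the hyperplane near the origin, and its conclusions hold over the residue field.

By part (1) of that lemma, the transpose of $\F(\psi)$ is $u\mapsto u\vartheta$, which commutes with the $E_i$. By part (2), each $\partial_i\vartheta$ is orthogonal to $\Delta(\la)$. The determinant \eqref{eq:qdet} in degree $m\al-\al_i$ does not lie in $\p$, so $\partial_i\vartheta=0$. Hence $u\mapsto u\vartheta$ commutes with the $F_i$ as well.
\end{proof}

\begin{lem}\label{lem:stable}
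Given $\la$ and $\beta$, the map $\Delta(\la)_{\la-\beta}\to\F_k(M_k(\hla))_{\la-\beta}$ is an isomorphism for $k\gg0$.
\end{lem}

\begin{proof}
Over $R$, consider the maps $\Delta(\la)\to\F_k(M_k(\hla))\to\F_k(W_k(\hla))=\nabla(\la)$ in weight $\la-\beta$. All three modules are free of rank $\PP(\beta)$, and the composite has determinant \eqref{eq:qdet}. Its prime divisors are finitely many of the form $\p=(\ell_{\al,m,n}(\la))$, each with multiplicity $\PP_{\al,m}(\beta)$. Choose $k$ so large that all the corresponding $\al+n\delta$ have positive degree.

By Lemma~\ref{lem:codim}, the cokernel of the second map at $\p$ is $\F_k(L_k(\hmu))$, where $\mu=\la-m\al$. That map is injective, so $L_k(\hmu)$ is acyclic. If $\al$ is non-isotropic, $L_k(\hmu)$ is a Verma module over the residue field. If $\al$ is isotropic, each Verma module in the string is an extension of two consecutive simple modules, all of them acyclic. In both cases $\dim\F_k(L_k(\hmu))_{\la-\beta}=\PP_{\al,m}(\beta)$. So the second map accounts for the whole determinant, and the first is an isomorphism.
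\end{proof}

For the rest of the paper we work over $\CC$.

\begin{prop}\label{prop:key}
For all $X\in D(\OO_\ka)$ and $\la\in\h^*$, the functor $\LF$ induces an isomorphism
\[
\RHom(X,W(\la))\cong\RHom_U(\LF(X),\nabla(\la)).
\]
\end{prop}

\begin{proof}
By Lemma~\ref{lem:devissage} we may take $X=M(\nu)$. Let $(\ast_k)$ be the analogous statement for $\F_k$, $W_k(\la)$ and all $X=M_k(\nu')$ with $\nu'\le\nu$. We prove $(\ast_k)$ for $k\ge0$ by descending induction.

If $\nu'\not\ge\la$, both sides vanish, by Lemma~\ref{lem:homology} and \eqref{eq:shapiro}. There are finitely many $\nu'$ with $\la\le\nu'\le\nu$. For each of them with $\nu'\ne\la$, the difference of the highest weights of $W_k(\la)$ and $M_k(\nu')$ has negative degree for $k\gg0$, by \eqref{eq:far}. It is then not of type $-$, so the left side is $\delta_{\nu'\la}\CC$ by Lemma~\ref{lem:homology}. By Lemma~\ref{lem:stable} and \eqref{eq:shapiro}, for $k\gg0$ the right side is $\RHom(\Delta(\nu'),\nabla(\la))=\delta_{\nu'\la}\CC$. For $\nu'=\la$ the map between them is non-zero, by Proposition~\ref{prop:acyclic}. So $(\ast_k)$ holds for $k\gg0$.

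Assume $(\ast_{k+1})$. By Lemma~\ref{lem:twist}(2), the statement holds for the pair $TM_k(\nu')$ and $TW_k(\la)=W_{k+1}(\la)$. Take a projective resolution of $M_k(\nu')$ by modules with finite Verma flags. Applying $T$ gives an $\F_{k+1}$-acyclic resolution of $TM_k(\nu')$. Hence the map on $\Ext$ groups induced by $\F_k\cong\F_{k+1}T$ is the composite of those induced by $T$ and by $\F_{k+1}$. Lemma~\ref{lem:twist}(3) now gives $(\ast_k)$.
\end{proof}

Say that an $\h^*$-graded space is \emph{of finite type} if its weight spaces are finite-dimensional and its weights lie in a finite union of sets $\la-Q^+$. We define two full triangulated subcategories:
\begin{itemize}
\item[] $\DD_\ka$ : those $Y\in D(\OO_\ka)$ for which $\bigoplus_iH_i(\hn^-,Y)$ is of finite type;
\item[] $\DD_q$ : those $Z\in D(U\text{-mod})$ for which $\bigoplus_iH^i(Z)$ is of finite type, and the numbers $c(\mu)$ with $\RHom(\Delta(\mu),Z)\ne0$ lie in a finite union of sets $r+\Z_+$.
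\end{itemize}
By Lemma~\ref{lem:homology}, $\DD_\ka$ contains the Wakimoto modules. It also contains the modules induced from finitely generated modules in the BGG category of $\g$. These include the Verma modules and the Weyl modules, that is, those induced from finite-dimensional weight modules.

\begin{thm}\label{thm:main}
Let $\g$ be a basic Lie superalgebra and let $\ka\ne0$. Then $U=U_\ka$, and the following hold.
\begin{itemize}
\item[(1)] $\LF(W(\la))\cong\nabla(\la)$ for all $\la\in\h^*$.
\item[(2)] $\RHom(X,Y)\cong\RHom_{U_\ka}(\LF(X),\LF(Y))$ for all $X\in D(\OO_\ka)$ and $Y\in\DD_\ka$.
\item[(3)] $\LF:\DD_\ka\to\DD_q$ is an equivalence of triangulated categories.
\end{itemize}
\end{thm}

\begin{proof}
We first prove (1)--(3) for $U$, and then identify $U$. Part (1) is contained in Propositions~\ref{prop:acyclic} and~\ref{prop:action}.

\emph{Step 1. Wakimoto towers.} Let $Y\in\DD_\ka$ have weights in $\Sigma$. Choose a finite union of sets $\la-Q^+$ containing the weights of $H_*(\hn^-,Y)$, and list it as $\mu_1,\mu_2,\dots$ with larger weights first. Starting from $Y'_0=Y$, we construct triangles
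\[
Y'_N\to Y'_{N-1}\to W(\mu_N)\otimes G_N
\]
in $\DD_\ka$, with weights in $\Sigma$, such that $Y'_N$ is built from modules $M(\mu_j)$ with $j>N$.

Put $G_N=H_*(\hn^-,Y'_{N-1})_{\mu_N}$. It is finite-dimensional, and it vanishes unless the highest weight of $W(\mu_N)$ lies in $\Sigma$. By Lemmas~\ref{lem:devissage} and~\ref{lem:homology},
\[
\RHom(Y'_{N-1},W(\mu_N))=\RHom(Y'_{N-1},M(\mu_N)^\vee)=G_N^*.
\]
The resulting canonical map $Y'_{N-1}\to W(\mu_N)\otimes G_N$ is an isomorphism on $\hn^-$-homology in weight $\mu_N$. By Lemma~\ref{lem:homology}, its fibre $Y'_N$ has the required property.

Let $Y_N$ be the cone of $Y'_N\to Y$. It is an iterated extension of the $W(\mu_j)\otimes G_j$ with $j\le N$. A given weight lies below only finitely many elements of $\Sigma$, so $Y'_N$ is exact in that weight for $N\gg0$. A given $\mu\in\h^*$ lies below only finitely many $\mu_j$, so $\LF(Y'_N)_\mu=0$ for $N\gg0$. Products in both categories are taken weight by weight. Therefore
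\begin{equation}\label{eq:holim}
Y=\holim Y_N,\qquad\LF(Y)=\holim\LF(Y_N).
\end{equation}
Since $\RHom$ commutes with homotopy limits in the second variable, (2) follows from Proposition~\ref{prop:key}. We also obtain
\begin{equation}\label{eq:G}
\RHom(\Delta(\mu_N),\LF(Y))=G_N ,
\end{equation}
and hence $\LF(Y)\in\DD_q$.

\emph{Step 2. Essential surjectivity.} Let $Z\in\DD_q$, and list a finite union of sets $\la-Q^+$ containing the weights of its cohomology as above. If a complex $Z'$ has no cohomology of weight $>\mu$, then $\RHom(Z',\nabla(\mu))=(Z'_\mu)^*$ by \eqref{eq:shapiro}. So the same construction gives $Z=\holim Z_N$, with $Z_0=0$ and triangles
\[
\nabla(\mu_N)\otimes G_N\to Z_N\to Z_{N-1},\qquad G_N=\RHom(\Delta(\mu_N),Z).
\]
By (1) and (2), these lift inductively to triangles $W(\mu_N)\otimes G_N\to Y_N\to Y_{N-1}$. By the energy condition, all $Y_N$ have weights in one set $\Sigma$. The tower is then eventually constant in each weight. So $Y=\holim Y_N$ lies in $\DD_\ka$, and the fibre of $Y\to Y_N$ is built from modules $M(\mu_j)$ with $j>N$. Thus \eqref{eq:holim} holds and $\LF(Y)\cong Z$. This proves (3).

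\emph{Step 3. The integral form.} We show that $(\La^+,\La^-)$ has the property in Proposition~\ref{prop:form}; this also completes the proof of that proposition. For $k=0$, an element of type $-$ has a positive integer as its coefficient of $\delta$. So Lemma~\ref{lem:homology} gives
\begin{equation}\label{eq:energy}
\RHom(M(\nu),W(\mu))=\RHom(M(\nu),M(\mu)^\vee)=\delta_{\nu\mu}\CC\qquad\text{if }c(\nu)-c(\mu)\notin\N .
\end{equation}
Let $\mathbb V\in\DD_\ka$ be the vacuum module, induced from the trivial $\g$-module. Then $\LF(\mathbb V)=\CC$ and $H_*(\hn^-,\mathbb V)=H_*(\n^-,\CC)$. In particular $\mathbb V$ is built from modules $M(\nu)$ with $c(\nu)=0$. Let $\beta>0$ be non-simple. By \eqref{eq:shapiro}, the quotients of $\La^-_\beta/\hbar$ and $\La^+_\beta/\hbar$ by the products of elements of smaller degree are dual to $\Ext^1(\CC,\nabla(-\beta))$ and $\Ext^1(\Delta(-\beta),\CC)$, respectively.

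If $-c(-\beta)\notin\N$, then (2) and \eqref{eq:energy} give
\[
\Ext^1(\CC,\nabla(-\beta))=\Ext^1(\mathbb V,W(-\beta))=\Ext^1(\mathbb V,M(-\beta)^\vee)=H_1(\n^-,\CC)^*_{-\beta}=0 .
\]
Now let $c(-\beta)\notin\N$. The tower of $\mathbb V$ involves only modules $W(\mu)$ with $c(\mu)\in\Z_+$. If $c(-\beta)\ne0$, then $\RHom(\Delta(-\beta),\CC)=0$ by \eqref{eq:G}. If $c(-\beta)=0$, then \eqref{eq:holim}, \eqref{eq:G} and \eqref{eq:energy} give
\[
\Ext^1(\Delta(-\beta),\CC)=\Ext^1(M(-\beta),\mathbb V)=H^1(\n,\CC)_{-\beta}=0 .
\]
Nakayama's lemma finishes the proof.
\end{proof}

Verma, Weyl and Wakimoto modules are acyclic for $\F$, so we obtain the following.

\begin{cor}\label{cor:ext}
If each of $X,Y\in\OO_\ka$ has a finite filtration by Verma, Weyl and Wakimoto modules, then $\Ext^i(X,Y)\cong\Ext^i_{U_\ka}(\F(X),\F(Y))$ for all $i$. In particular,
\[
\Ext^i(W(\la),W(\mu))\cong\Ext^i_{U_\ka}(\nabla(\la),\nabla(\mu)),
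\]
and $\F$ is an equivalence from $\hg$-modules with a finite Wakimoto flag to $U_\ka$-modules with a finite coVerma flag.
\end{cor}

\begin{rem}
For $i=0$ the corollary identifies homomorphisms of Wakimoto modules with singular vectors in right Verma modules over $U_\ka$. By \eqref{eq:psi} and its proof, every such homomorphism is a screening integral, where the integrals attached to divided powers are defined as limits at $\hbar=0$.
\end{rem}

\section{Irreducible characters}\label{sec:char}

Simple modules need not lie in $\DD_\ka$; the integrable modules over an affine Lie algebra do not. However, $\DD_\ka$ contains the indecomposable projectives of all truncated categories, and these determine $\OO_\ka$. We first describe the images of the Verma modules intrinsically.

\begin{prop}\label{prop:theta}
Up to isomorphism, $\Theta(\la):=\F(M(\la))$ is the only $U_\ka$-module $\Theta$ with the character of $\Delta(\la)$ such that, for all $\mu\ne\la$,
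\[
\Ext^*(\Theta,\nabla(\mu))=0\ \text{ if }c(\mu)-c(\la)\in\Z_+,\qquad \Ext^*(\Delta(\mu),\Theta)=0\ \text{ otherwise}.
\]
\end{prop}

\begin{proof}
The module $\F(M(\la))$ satisfies the first condition by \eqref{eq:energy} and the second by \eqref{eq:G}. Let $\Theta$ and $\Theta'$ be two such modules. The coVerma tower of $\Theta'$ involves $\nabla(\la)$ once, and otherwise only modules $\nabla(\mu)$ with $c(\mu)-c(\la)\in\Z_+$. So $\RHom(\Theta,\Theta')=\RHom(\Theta,\nabla(\la))=\CC$, and the non-zero homomorphisms are non-zero in weight $\la$. This applies to each ordered pair formed from $\Theta$ and $\Theta'$. Hence the composites in both directions are non-zero scalars.
\end{proof}

\begin{thm}\label{thm:char}
The characters of the irreducible highest weight $\hg$-modules of non-critical level are determined by $U_\ka$, as follows. Fix $\la$, and let $\Xi$ be the set of $\nu\in\h^*$ such that $\nu-c(\nu)\delta$ is a weight of $M(\la)$. For $\mu\in\Xi$ there is a unique indecomposable $U_\ka$-module $\Pi(\mu)$ such that
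\begin{itemize}
\item[(1)] $\Pi(\mu)$ has a finite filtration by modules $\Theta(\nu)$ with $\nu\in\Xi$, whose top quotient is $\Theta(\mu)$;
\item[(2)] $\Ext^1(\Pi(\mu),\Theta(\nu))=0$ for all $\nu\in\Xi$.
\end{itemize}
For all $\mu,\nu\in\Xi$ we have $[M(\nu):L(\mu)]=(\Pi(\mu):\Theta(\nu))$. Inverting this unitriangular matrix expresses $\ch L(\la)$ in terms of Verma characters.
\end{thm}

\begin{proof}
Let $\Sigma$ be the set of weights of $M(\la)$. By Corollary~\ref{cor:ext}, $\F$ is an equivalence of exact categories from the modules in $\OO_\ka\cap\OO^\Sigma$ with a finite Verma flag to the modules with a finite filtration by the $\Theta(\nu)$, $\nu\in\Xi$. The kernel of a surjection between modules with Verma flags has a Verma flag. So condition (2) says that the corresponding $\hg$-module is projective in $\OO^\Sigma$, and $\Pi(\mu)$ is the image of the projective cover of $L(\mu)$. The formula is then BGG reciprocity.
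\end{proof}

\end{document}
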